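\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\CP}{\mathbf{CP}^2}
\newcommand{\cpbar}{\overline{\mathbf{CP}}{}^2}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\qq}{\mathfrak q}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wt}{\operatorname{wt}}

\title{$U(3)$ monopoles and spheres in $\CP\#\CP$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The genus bounds that come from branched covers and from the $10/8$ theorem concern only divisible or characteristic homology classes. We prove a bound on double points that holds for every class $(a,b)$ in $\CP\#\CP$: an immersed sphere with $\delta_+$ positive double points satisfies $a^2+b^2\le 4\delta_++10$. It follows that $(a,b)$ is represented by a smoothly embedded sphere if and only if $a^2+b^2\le 9$. We also show that there are knots which are not smoothly slice in $\CP\#\CP$.

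The proofs rest on a constraint on the Seiberg-Witten invariants of manifolds with $b_2^+=1$, which we obtain from a $\Z/p$ action on a moduli space of $U(3)$ monopoles with three spinors.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1961, Kervaire and Milnor \cite{KeM} showed that a homology class in a simply connected smooth 4-manifold need not be represented by a smoothly embedded 2-sphere. The classes that are so represented have long been known for $\CP$, for $S^2\times S^2$ (Kuga \cite{Kuga}), and for $\CP\#\cpbar$. For $\CP\#\CP$ the problem has remained open; see \cite{Lawson,Nouh,MMRS} for the history of surfaces in this manifold.

The known obstructions use branched covers \cite{HS,Rochlin} or spin structures. For example, Bryan \cite{Bryan} deduced from an equivariant form of Furuta's $10/8$ theorem \cite{Furuta} that a surface of genus $g$ in the class $(a,b)$ satisfies
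$$
g\ge \tfrac{5}{16}(a^2+b^2)-\tfrac52\qquad\text{if } a\equiv b\equiv 2 \bmod 4 .
$$
Such arguments cannot reach a primitive non-characteristic class. They survive connected sum with $S^2\times S^2$ with a bounded loss, and after two such sums the class becomes a sphere \cite{Wall}. The Seiberg-Witten invariants of $\CP\#\CP$ vanish, and Strle's bounds \cite{Strle} require two disjoint surfaces. As far as we know, no primitive non-characteristic class, not even $(3,2)$, had been shown to be non-spherical.

Throughout, $M$ is a closed, connected, oriented, smooth 4-manifold with $H_1(M;\Z)=0$ and with the intersection form of $\CP\#\CP$. Our main result applies to all classes.

\begin{thm}\label{thm:A}
Suppose that $\Sigma\in H_2(M;\Z)$ is represented by a generically immersed sphere with $\delta_+$ positive double points and any number of negative double points. Then
$$
\Sigma^2\le 4\delta_++10 .
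$$
\end{thm}

Equality holds for the connected sum of two nodal cubics. The case $\delta_+=0$ leads to the solution of the sphere problem.

\begin{thm}\label{thm:B}
The class $(a,b)\in H_2(\CP\#\CP;\Z)$ is represented by a smoothly embedded sphere if and only if $a^2+b^2\le 9$.
\end{thm}

By contrast, every primitive non-characteristic class is represented by a locally flat sphere \cite{LW}. Likewise, every knot bounds a locally flat disc in punctured $\CP\#\CP$ \cite{KPRT}. To our knowledge it was not known whether some knot fails to bound a smooth one (see \cite{MMRS}).

\begin{thm}\label{thm:C}
Let $g\ge 7$. If the left-handed $(2,2g+1)$ torus knot in $\partial(M\setminus \mathring B^4)$ bounds a smooth disc in the class $\Sigma$, then
$$
4g\le \Sigma^2\le 4g+4 .
$$
Consequently this knot is not smoothly slice in $\CP\#\CP$ for a set of $g$ of density one, which contains $g=23$.
\end{thm}

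\begin{rem}
We do not obtain a bound for embedded surfaces of arbitrary genus, nor for sums of three or more copies of $\CP$. We also do not know whether the coefficient $4$ in Theorem \ref{thm:A} is optimal for large classes; sums of algebraic curves have $\Sigma^2\sim2\delta_+$.
\end{rem}

As in Kuga's argument, we blow up and do surgery on the sphere. In his case the result is a definite manifold, and Donaldson's theorem applies. In ours it is a manifold $Y$ with $H_1(Y;\Z)=0$ and $b_2^+(Y)=1$, whose intersection form gives no contradiction, so a finer constraint is needed. Choose a component of the positive cone in $H^2(Y;\R)$, called the forward cone. Let $\B$ be the set of characteristic classes whose Seiberg-Witten invariant is non-zero in the corresponding large perturbation chamber (see \S\ref{subsec:invariants}).

\begin{thm}\label{thm:D}
Let $h$ lie in the forward cone of $Y$. The function $c\mapsto c\cdot h$ attains its minimum on $\B$ at a non-empty finite set $\F_h$. Every $c\in\F_h$ satisfies
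$$
c^2=10-b_2(Y).
$$
The difference of any two elements of $\F_h$ lies in the span of the integral classes $E$ with $E\cdot h=0$ and $E^2=-1$.
\end{thm}

Thus, if $h^\perp$ contains no class of square $-1$, then $h$ singles out a class with the numerical properties of a canonical class. For rational surfaces this may be compared with the work of Friedman and Morgan \cite{FM}.

Call a subset $\F\subset\B$ a \emph{face} if $c_1,c_2,c_3\in\B$ and $c_1+c_2+c_3\in\F+\F+\F$ together imply $c_1,c_2,c_3\in\F$. Theorem \ref{thm:D} follows from the next result and the blow-up formula.

\begin{thm}\label{thm:E}
Suppose that $\{c,c'\}$ is a face of $\B$ with $c^2=c'^2=10-b_2(Y)$ and $(c-c')^2<0$. Then $(c-c')^2=-4$.
\end{thm}

To prove this we let $\Z/p$ act on a moduli space of $U(3)$ monopoles with three spinors. The fixed points are triples of ordinary monopoles, and their linking numbers add up to zero. The use of non-abelian monopoles as a cobordism is due to Pidstrigach and Tyurin \cite{PT} and was developed in \cite{FL,Teleman}; see \cite{Zentner} for higher rank. Localization with respect to the symmetries of several spinors appears in \cite{DGP} and, for Quot schemes, in \cite{OP}.

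Two difficulties have to be overcome. First, equations with several spinors are in general non-compact \cite{HW}. We show that a large perturbation, of the kind introduced by Taubes \cite{Taubes}, separates off a part of the moduli space which is compact up to bubbling. Second, there are fixed points in the lower Uhlenbeck strata. We show by a homological argument, with no gluing theory, that they contribute nothing.

Section \ref{sec:SW} constructs the moduli space. Section \ref{sec:equiv} carries out the localization and proves Theorems \ref{thm:E} and \ref{thm:D}. Section \ref{sec:app} contains the applications to spheres and knots.

\section{Seiberg-Witten Theory}\label{sec:SW}

In this section and the next, $Y$ is a closed, connected, oriented, smooth 4-manifold with $H_1(Y;\Z)=0$ and $b_2^+(Y)=1$. We identify $H_2$ with $H^2$, and spin$^c$ structures with characteristic classes. Unmarked norms of sections are $L^2$ norms.

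\subsection{The equations and the invariants.}\label{subsec:invariants}

Fix a metric, a spin$^c$ structure $c_0$ with spinor bundles $W^\pm$, and a spin$^c$ connection. Let $\hh$ be the bundle of traceless Hermitian endomorphisms of $W^+$; Clifford multiplication identifies it with $i\Lambda^+$. For a unitary connection $A$ on a Hermitian bundle $V$, the Dirac operator on $W^+\otimes V$ satisfies
\begin{equation}\label{eq:weitz}
D_A^*D_A=\nabla_A^*\nabla_A+\tfrac14\operatorname{scal}+f(A).
\end{equation}
Here $f(A)\in\Gamma(\hh\otimes\operatorname{Herm}V)$ is Clifford multiplication by $F_A^+$ plus a fixed central term.

Let $V$ have rank $n=1$ or $3$, and let $\Phi=(\Phi_1,\dots,\Phi_n)$ consist of $n$ sections of $W^+\otimes V$. Write $\mu(\Phi)$ for the component of $\sum\Phi_j\Phi_j^*$ in $\hh\otimes\operatorname{Herm}V$. For $\eta\in\Gamma(\hh)$ the monopole equations are
\begin{equation}\label{eq:mono}
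D_A\Phi_j=0\quad(1\le j\le n),\qquad f(A)=\mu(\Phi)-\eta\otimes1 .
\end{equation}
Configurations are of class $L^2_4$, gauge transformations are unitary automorphisms of $V$ of class $L^2_5$, and the equations take values in $L^2_3$.

When $V=L$ is a line bundle, these are the Seiberg-Witten equations for $c=c_0+2c_1(L)$. The moduli space $M_c$ has expected dimension $2e(c)$, where
$$
e(c)=\tfrac18\bigl(c^2-10+b_2(Y)\bigr),
$$
and the Dirac operator has complex index $e(c)+1$.

Let $\omega\in\Gamma(\hh)$ correspond to a non-zero harmonic self-dual form. Define $[\omega]\in H^2(Y;\R)$ by $\langle f(A),\omega\rangle_{L^2}=-c\cdot[\omega]$, and choose the sign of $\omega$ so that $[\omega]$ is in the forward cone. Reducible solutions exist exactly when $\langle\eta,\omega\rangle=c\cdot[\omega]$. We write $\SW(c)$ for the invariant in the chamber
\begin{equation}\label{eq:chamber}
\langle\eta,\omega\rangle>c\cdot[\omega].
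\end{equation}
It is the homology class of $M_c$ in the space of irreducible configurations modulo gauge, which has the homotopy type of $\mathbf{CP}^\infty$. Up to sign it depends only on $c$ and the forward cone. Put $\B=\B(Y)=\{c:\SW(c)\neq0\}$.

\begin{lem}\label{lem:proper}
The set $\B$ is non-empty. If $h$ is in the forward cone and $C\in\R$, only finitely many $c\in\B$ satisfy $c\cdot h\le C$.
\end{lem}

\begin{proof}
For $\eta=0$ the usual a priori estimate shows that $M_c$ is empty when $|c\cdot[\omega]|$ exceeds some constant $C_0$. Hence $c\cdot[\omega]\ge-C_0$ on $\B$. By the wall crossing formula \cite{KM}, $\SW(c)=\pm1$ if $c\cdot[\omega]>C_0$ and $e(c)\ge0$. Since $e\ge0$ on $\B$, any limiting direction of an infinite subset of $\B$ lies in the closure of the forward cone, and so pairs positively with $h$.
\end{proof}

We will use two standard results.

\begin{thm}[\cite{FS}; {\cite[Theorem 1.3]{OSthom}}]\label{thm:known}
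\hfill
\begin{enumerate}
\item[(a)] Let $E_1,\dots,E_n$ be the exceptional classes of $Y\#n\cpbar$. Then $\B(Y\#n\cpbar)$ consists of the classes $c+\sum(2a_i+1)E_i$ with $c\in\B(Y)$, $a_i\in\Z$ and $\sum a_i(a_i+1)/2\le e(c)$.
\item[(b)] Let $v$ be the class of a connected embedded surface of genus $\gamma$ in $Y$, with $v^2<0$. If $c\in\B$ and $c\cdot v\ge2\gamma-v^2$, then $c+2v\in\B$.
\end{enumerate}
\end{thm}

Both are proved by stretching a neck around a negative definite piece. The perturbation can be supported away from that piece and taken so large that \eqref{eq:chamber} holds for all the classes being compared. For $\gamma>0$, the case $b_2^+=1$ of (b) is part of the statement in \cite{OSthom}. Adding a handle reduces the case of spheres to $c\cdot v=-v^2$. In that case both spin$^c$ structures have Dirac index zero on the disc bundle, which has positive scalar curvature, and both moduli spaces are identified with the same moduli space on its complement.

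\subsection{A gap in the norm of the spinor.}

From now on $\eta=r\omega+\eta_0$, with $r$ large and $\sup|\eta_0|\le1$. In rank three the map $\mu$ has non-trivial zeros, and the usual a priori bound on $\Phi$ fails. The following estimate replaces it.

\begin{lem}\label{lem:gap}
Fix the first Chern class of a rank three bundle $V$. There are constants $C$ and $r_0$, independent of $c_2(V)$, with the following property. Suppose that $r\ge r_0$ and
$$
\sup|D_A\Phi|\le2,\qquad \sup|f(A)-\mu(\Phi)+r\omega\otimes1|\le2,\qquad\|\Phi\|^2\le r^{3/2}.
$$
Then $\|\Phi\|^2+\|f(A)\|^2\le Cr$. Moreover, at some point of $Y$ the contractions of $\Phi_1,\Phi_2,\Phi_3$ with a single spinor form a basis of $V$.
\end{lem}

\begin{proof}
The number $\langle f(A),\omega\otimes1\rangle_{L^2}$ depends only on $c_1(V)$. Therefore
$$
\langle f(A)\Phi,\Phi\rangle=\langle f(A),\mu(\Phi)\rangle\ge\tfrac12\|f(A)\|^2-Cr .
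$$
Put $\rho=\mu(\Phi)-r\omega\otimes1$. Formula \eqref{eq:weitz} and the Kato and Sobolev inequalities give
\begin{equation}\label{eq:energy}
\|\Phi\|_{L^4}^2+\|f(A)\|^2+\|\rho\|^2\le C(\|\Phi\|^2+r).
\end{equation}
Let $\pm\theta(y)$ be the eigenvalues of $r\omega(y)$, with $\theta\ge0$. Let $\Omega$ be the set where $\theta=0$ or $|\rho|>\theta/2$. For each $\epsilon>0$,
$$
\vol\Omega\le\vol\{|\omega|\le\epsilon\}+C\epsilon^{-2}r^{-2}\|\rho\|^2 .
$$
The zero set of $\omega$ has measure zero by unique continuation, and $\|\rho\|^2\le Cr^{3/2}$. So $\vol\Omega\to0$ uniformly as $r\to\infty$.

At a point outside $\Omega$, use the eigenvectors of $\omega$ to write $\Phi=(\alpha,\beta)$ with $\alpha,\beta:\mathbf C^3\to V_y$. The first row of $\mu(\Phi)$ is $\bigl(\frac12(\alpha\alpha^*-\beta\beta^*),\ \alpha\beta^*\bigr)$. In operator norms, we get
$$
\theta\le\alpha\alpha^*-\beta\beta^*\le3\theta,\qquad|\alpha\beta^*|\le\theta/2 .
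$$
Since $\alpha$ is a square matrix, it is invertible, with $|\alpha^{-1}|^2\le1/\theta$. Thus $|\beta|^2\le\theta/4$ and $|\alpha|^2\le13\theta/4$. This proves the last assertion, and shows that $|\Phi|^2\le Cr$ outside $\Omega$. Hence
$$
\|\Phi\|^2\le Cr+(\vol\Omega)^{1/2}\|\Phi\|_{L^4}^2\le Cr+C(\vol\Omega)^{1/2}(\|\Phi\|^2+r).
$$
For large $r$ this gives $\|\Phi\|^2\le Cr$, and \eqref{eq:energy} bounds $f(A)$.
\end{proof}

\subsection{The $\Z/p$ action and equivariant perturbations.}

Let $p\ge5$ be a prime. The group $G=\Z/p$ of $p$-th roots of unity acts on rank three configurations by
$$
\zeta\cdot(A,\Phi_1,\Phi_2,\Phi_3)=(A,\zeta^{-1}\Phi_1,\Phi_2,\zeta\Phi_3).
$$
We need equivariant perturbations that behave well under bubbling. We build them from the operator $R_A=(1+\nabla_A^*\nabla_A)^{-1}$ on sections of $V$.

Fix countable dense sets of smooth complex functions and of smooth sections of $W^\pm$ and $\hh$. In either rank, a \emph{$j$-word} is a section of $V$ obtained from
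$$
(1+|\Phi_j|^2)^{-1/2}\langle\Phi_j,\psi\rangle,\qquad\psi\in\Gamma(W^+),
$$
by finitely many applications of $R_A$ and multiplications by functions. The section $\psi$ and the functions are taken from the fixed sets. Each word is a smooth gauge equivariant map from configurations to $L^2_4(V)$. By the maximum principle $R_A$ does not increase sup norms, so each word has a sup bound independent of the configuration.

\begin{lem}\label{lem:words}
For each configuration there is a parallel subbundle $V_j\subset V$ such that $\Phi_j$ is a section of $W^+\otimes V_j$ and the $j$-words span a dense subspace of $L^2_4(V_j)$.
\end{lem}

\begin{proof}
Let $\Pi$ be the $L^2$ projection onto the closed span of the $j$-words. It commutes with multiplication by functions, so it is a measurable field of projections of $V$. It also commutes with the self-adjoint operator $R_A$. Hence it preserves $L^2_4=R_A^2(L^2)$, and the field is of class $L^2_4$. For every function $\chi$, it commutes with $[\nabla_A^*\nabla_A,\chi]=\Delta\chi-2\nabla_{\operatorname{grad}\chi}$, so it is parallel. Let $V_j$ be its image. Applying $R_A^2$ turns density in $L^2$ into density in $L^2_4$.
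\end{proof}

Call a rank three configuration \emph{full} if every $\Phi_j$ is non-zero and $V_1+V_2+V_3=V$. This is an open condition, and the configurations of Lemma \ref{lem:gap} satisfy it. The gauge group acts freely on full configurations. Call a full configuration \emph{split} if the $V_j$ are mutually orthogonal. It is then the direct sum of three irreducible rank one configurations.

Consider the gauge invariant functions
\begin{equation}\label{eq:z}
z=\langle w,w'\rangle_{L^2},\qquad w\text{ an $i$-word},\quad w'\text{ a $j$-word},\quad i\ne j .
\end{equation}
They transform under $G$ with the non-zero weight $i-j$. By Lemma \ref{lem:words}, a full configuration is split exactly when all of them vanish. It follows that the gauge class of a full configuration is fixed by $G$ if and only if it is split.

An \emph{elementary perturbation} adds a term
$$
z^a\,\psi\otimes w\qquad\text{or}\qquad\tau\otimes(z^a\,w\otimes w'^*+\text{adjoint})
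$$
to one of the Dirac equations or to the curvature equation, respectively. Here $z$ is as in \eqref{eq:z}, $w$ and $w'$ are arbitrary words, and $\psi\in\Gamma(W^-)$ and $\tau\in\Gamma(\hh)$ belong to the fixed sets. The exponent $a\ge2$ is chosen to make the equations $G$-equivariant, which is possible because $z$ has non-zero weight. These terms vanish, with their first derivatives, at split configurations.

Enumerate them as $\qq_1,\qq_2,\dots$, and form the Banach space of sums $\qq=\sum x_\nu\qq_\nu$ with norm $\sum C_\nu|x_\nu|$. By a diagonal argument we can choose the $C_\nu$ so that these sums converge with all derivatives on bounded sets of configurations, for each bundle and each Sobolev norm $L^q_k\subset C^0$ with integral $q,k$. We also arrange that the norm of $\qq$ dominates its sup norm. We always take $\qq$ of norm less than one.

We need a second kind of perturbation, which does move the split solutions. Fix $j$ and $j$-words $w_1,\dots,w_J$. For a parameter $t=(\psi_1,\dots,\psi_J,\tau)\in\Gamma(W^-)^J\times\Gamma(\hh)$, add
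\begin{equation}\label{eq:aux}
\sum_a\psi_a\otimes w_a\qquad\text{and}\qquad\tau\otimes\sum_aw_a\otimes w_a^*
\end{equation}
to the right sides of the $j$-th Dirac equation and of the curvature equation. These terms are $G$-equivariant, and they also make sense in rank one. On a split configuration they change only the equations for the $j$-th summand.

For the rest of this section, $t$ ranges over a finite dimensional space $T$ of smooth parameters, possibly $T=0$. A \emph{solution} is a triple $(t,A,\Phi)$ satisfying \eqref{eq:mono} perturbed by $\qq$ and \eqref{eq:aux}. By elliptic regularity, solutions are smooth in a suitable gauge.

Fix a rank three bundle $V$, and let $V^{(l)}$ be the bundle with the same $c_1$ and with $c_2(V^{(l)})=c_2(V)-l$. Let $d$ be the index of \eqref{eq:mono} on $V$, modulo gauge.

\begin{lem}\label{lem:trans}
For generic $\qq$ and all $l\ge0$, the moduli space of full non-split solutions on $V^{(l)}$ is a transversely cut out manifold of dimension $d+\dim T-6l$. It has a $G$-invariant orientation.
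\end{lem}

\begin{proof}
At a full non-split configuration some $z$ is non-zero, and the words span a dense subspace of $L^2_4(V)$. So the values of the elementary perturbations span a dense subspace of the target of the equations. The perturbations change the linearization by compact operators, and the Sard-Smale theorem applies.

Lowering $c_2$ by one lowers the index of $d_A^*+d_A^+$ by $12$, and raises the real index of each of the three Dirac operators by $2$. The determinant line of $d_A^*+d_A^+$ is orientable over the space of $U(3)$ connections modulo gauge \cite[\S3]{Don}, and the Dirac operators are complex. This gives the orientation. It is invariant because $G$ lies in a circle acting on the configuration space.
\end{proof}

\subsection{Compactness.}

An \emph{ideal solution} of level $l$ is the gauge class of a solution on $V^{(l)}$, together with a point $\mathbf y\in\Sym^lY$. A sequence of ideal solutions converges if the parameters $t$ converge, the measures $|F_A|^2+8\pi^2\sum_{y\in\mathbf y}\delta_y$ converge weakly, and the configurations converge up to gauge in $L^q_{1,loc}$, for all $q<\infty$, away from the limiting points. As in \cite[\S4.4]{DK}, this defines a metrizable topology.

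\begin{prop}\label{prop:compact}
For each $C$, the space of ideal solutions with $|t|\le C$ and $\|\Phi\|\le C$ is compact and meets finitely many levels. The function $\|\Phi\|$ is continuous, and the full ideal solutions form an open set.
\end{prop}

\begin{proof}
The perturbing terms are uniformly bounded. Hence $|D_A\Phi|\le C$ and $\langle f(A),\mu(\Phi)\rangle\ge-C|\Phi|^2$ pointwise; the constants may now depend on $r$. Let $b=0$ or $b\ge1$, and put $\varphi=|\Phi|^{b+1}$. Apply \eqref{eq:weitz} to $|\Phi|^b\Phi$ and use Kato's inequality to get
$$
\|d\varphi\|\le\tfrac{b}{b+1}\|d\varphi\|+C(\|\varphi\|+1).
$$
Thus $\|\varphi\|_{L^4}\le C(b+1)(\|\varphi\|+1)$. Iterating with $b+1=1,2,4,\dots$ bounds $\sup|\Phi|$. The curvature equation then bounds $\sup|F_A^+|$, and the Chern-Weil formula bounds $\|F_A\|$ and $l$.

It therefore suffices to consider a sequence $(t_n,A_n,\Phi_n)$ on a fixed bundle. We use Uhlenbeck's gauge fixing theorem \cite{U1}, the elliptic estimates for $d^*+d^+$ and $D$, and the patching argument of \cite[\S4.4]{DK}. They give a subsequence which converges up to gauge, weakly in $L^q_{1,loc}$ for all $q$, outside a finite set $S$.

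The limit connection $A$ has finite energy. By \cite[Theorem 2.1]{U2} it extends across $S$ as an $L^2_1$ connection, locally in Coulomb gauge. Since $F_A^+$ is bounded, the extension is of class $L^q_1$. The limit $\Phi$ is bounded, and so is $D_A\Phi$, so $\Phi$ also extends in $L^q_1$.

We claim that each word converges, locally uniformly outside $S$, to the same word of $(A,\Phi)$. Only the operator $R_A$ needs comment. Suppose that $w_n\to w$ in this sense. The sections $R_{A_n}w_n$ are uniformly bounded, and their covariant derivatives are bounded in $L^2$. By local estimates a subsequence converges outside $S$ to some $w'\in L^2_1$ with $(1+\nabla_A^*\nabla_A)w'=w$ there. A finite set has zero capacity, so this equation holds on $Y$, and $w'=R_Aw$. This proves the claim.

By bounded convergence, the functions $z$ converge, and the perturbing terms converge in $L^q$. So the limit is a solution, and the convergence is strong in $L^q_{1,loc}$. Since $F^+_{A_n}$ is bounded, the energy lost at a point of $S$ is the loss in the Chern-Weil integral. As for instantons, this is $8\pi^2$ times a non-negative integer, and these integers add up to the drop in $c_2$. The last assertion follows from the bounded convergence of $\Phi$ and of the words.
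\end{proof}

On each level the topology is that of the moduli space times $\Sym^lY$. Split solutions do not bubble, because a $U(1)$ connection with bounded energy and bounded $F^+$ has curvature bounded in every $L^q$.

\section{Equivariant cohomology}\label{sec:equiv}

We now extract a congruence from the $G$ action. We use sheaf cohomology with coefficients in $\Fp$. The equivariant groups with compact supports, $H^*_{G,c}(Z)$, are those of $Z\times_GS^{2n+1}$ for large $n$. We have $H^*(BG)=\Lambda[x]\otimes\Fp[u]$, where $\deg x=1$ and $u$ is the Euler class of the representation of weight one. Put $\xi_a=xu^{a-1}\in H^{2a-1}(BG)$.

\subsection{Linking numbers.}

By a \emph{$d$-cycle} we mean a locally compact metrizable $G$-space $Z$ with the following structure. The free part $Z^*=Z\setminus Z^G$ contains an invariant open set $Z^{top}$ which is a smooth $d$-manifold with an invariant orientation, and
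$$
H^i_c\bigl((Z^*\setminus Z^{top})/G\bigr)=0\qquad\text{for } i\ge d-1 .
$$
Nothing is assumed about the structure of $Z$ near $Z^G$. The connecting homomorphism, followed by integration, defines
$$
\lambda_Z:H^{d-1}_{G,c}(Z^G)\to H^d_c(Z^*/G)\cong H^d_c(Z^{top}/G)\to\Fp .
$$
For a complex representation $H$ with no trivial summand, let $\wt(H)\in\Fp^\times$ be the product of its weights.

\begin{lem}\label{lem:link}
\hfill
\begin{enumerate}
\item[(a)] If $Z$ is compact, $\lambda_Z$ vanishes on classes pulled back from $BG$.
\item[(b)] The map $\lambda$ is compatible with extension by zero from invariant open sets.
\item[(c)] Let $\ZZ$ be a $(d+k)$-cycle, and let $\phi$ be an equivariant map from $\ZZ$ to an oriented representation of dimension $k$, smooth and transverse to $0$ on $\ZZ^{top}$. Suppose that $Z=\phi^{-1}(0)$ is a $d$-cycle with $Z^{top}=Z\cap\ZZ^{top}$. Let $\Theta$ be the pull-back of the Thom class. Then $\lambda_Z(\xi)=\pm\lambda_{\ZZ}(\Theta\cup\xi)$, and the sign is $+$ if $k$ is even.
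\item[(d)] Let $H^1,H^2$ be complex representations with no trivial summand, and let $a=\dim H^1-\dim H^2\ge1$. Let $Z$ be the zero set of a smooth equivariant map from an open ball in $H^1$ to $H^2$, transverse to $0$ away from the origin. For a suitable universal normalization of $x$,
$$
\lambda_Z(\xi_a)=\wt(H^2)/\wt(H^1).
$$
\end{enumerate}
\end{lem}

\begin{proof}
In (a) the class extends over $Z$, so the connecting homomorphism kills it. Part (b) is naturality.

In (c), the class $\Theta$ is supported on $Z$. Cup product with it therefore maps the long exact sequence in $H^*_{G,c}$ of $(Z,Z^G)$ to that of $(\ZZ,\ZZ^G)$, up to the usual sign. On the top strata it is the Gysin map of a submanifold, which commutes with integration.

For (d), part (c) gives $\lambda_Z(\xi_a)=\wt(H^2)\lambda_{H^1}(\xi_b)$, where $b=\dim H^1$. The last factor is the integral of $\xi_b$ over the lens space $S(H^1)/G$. When all weights are one, this is a non-zero number, independent of $b$ by (c), and we normalize it to be $1$. The general case follows by raising each coordinate to the power given by its weight, which is an equivariant map of degree $\wt(H^1)$.
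\end{proof}

\subsection{Moduli spaces with vanishing invariant.}

The next lemma concerns only the rank one equations. It realizes the vanishing of an invariant inside a finite dimensional family.

\begin{lem}\label{lem:null}
Suppose that $M_c$ is regular, contains no reducibles, and has zero invariant. Then there are words $w_1,\dots,w_J$, a finite dimensional space $T$ of smooth parameters for \eqref{eq:aux}, and an open subset $P$ of the parametrized moduli space of irreducible solutions, such that:
\begin{enumerate}
\item[(i)] $P$ is an oriented manifold, and $M_c$ is the regular fibre of $P\to T$ over $0$;
\item[(ii)] $M_c$ is null-homologous in $P$.
\end{enumerate}
\end{lem}

\begin{proof}
In the space of irreducible configurations modulo gauge, choose a compact set $K\supset M_c$ in which $M_c$ is null-homologous. By Lemma \ref{lem:words} and compactness, there are words $w_1,\dots,w_J$ such that $\varrho=\sum|w_a|^2$ is nowhere zero for all configurations in a neighborhood $U$ of $K$.

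Let $\mathcal T$ be the Hilbert space of all parameters of class $L^2_3$, and let $\mathcal N\subset\mathcal T\times U$ be the space of solutions. The derivative of the equations with respect to $t$ is onto. So $\mathcal N$ is a Hilbert manifold, and the projection $\pi:\mathcal N\to\mathcal T$ is Fredholm. Its determinant line is that of the Seiberg-Witten equations, and is therefore oriented. The formulas
$$
\psi_a=\varrho^{-1}\langle D_A\Phi,w_a\rangle,\qquad\tau=\varrho^{-1}\bigl(f(A)-\mu(\Phi)+\eta\bigr)
$$
define a section $U\to\mathcal N$ which has $t=0$ on $M_c$. Thus $M_c=\pi^{-1}(0)$ is null-homologous in the compact image $K'\subset\mathcal N$ of $K$.

Choose finite dimensional spaces $T_1\subset T_2\subset\cdots$ of smooth parameters with dense union. Let $\pi_n$ be $\pi$ followed by projection onto $T_n^\perp$. For some $n_0$, the derivative $d\pi_{n_0}$ has a smooth bounded right inverse $Q$ on a neighborhood $U'$ of $K'$. For $n\ge n_0$, the restriction of $Q$ to $T_n^\perp$ is a right inverse of $d\pi_n$. Hence $P=U'\cap\pi^{-1}(T_n)$ satisfies (i).

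Along the flow of the vector field $-Q\pi_n$, the map $\pi_n$ decays exponentially. The trajectory starting at $y$ therefore has length at most $\sup\|Q\|\cdot|\pi_n(y)|$. Since $\pi_n\to0$ uniformly on $K'$, for large $n$ the trajectories starting in $K'$ stay in $U'$ and converge uniformly. Their endpoints define a continuous map $K'\to P$ which is the identity on $M_c$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:E}}

Write $(c-c')^2=-4k$, and suppose that $k\ge2$. Choose a prime $p>2^k+2$ which does not divide $\SW(c)\SW(c')$. Let $L,L'$ be the line bundles corresponding to $c,c'$, and put $V=L\oplus L\oplus L'$. Take $r$ large. Choose $\eta_0$ so that all the rank one moduli spaces are regular and contain no reducibles.

With $T=0$, let $Z$ be the space of ideal solutions with $\|\Phi\|^2\le r^{3/2}$. By Lemma \ref{lem:gap} and Proposition \ref{prop:compact}, $Z$ is a compact open subset of the space of full ideal solutions.

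\smallskip
\emph{The fixed set.} A split solution is a sum of three Seiberg-Witten solutions. These satisfy $|\Phi_j|^2\le Cr$ by the maximum principle, so every split ideal solution lies in $Z$. Rank three bundles on $Y$ are classified by $c_1$ and the Dirac index. Hence $Z^G$ is the disjoint union of the spaces
$$
Z_{\mathbf c}=M_{c_1}\times M_{c_2}\times M_{c_3}\times\Sym^lY,
$$
where $\mathbf c=(c_1,c_2,c_3)$ satisfies
$$
c_1+c_2+c_3=2c+c',\qquad l=e(c_1)+e(c_2)+e(c_3)\ge0 .
$$
These spaces do not depend on $\qq$. Only finitely many are non-empty, since the energy is bounded on $Z$.

If $Z_{\mathbf c}$ is non-empty, Lemma \ref{lem:gap} gives $|c_j\cdot[\omega]|\le C\sqrt r$. So for large $r$ the inequality \eqref{eq:chamber} holds for each $c_j$, and $M_{c_j}$ represents $\SW(c_j)$. We may assume the same for $c$ and $c'$.

Call $\mathbf c$ \emph{principal} if it is a permutation of $(c,c,c')$. Because $\{c,c'\}$ is a face, every other triple has an entry $c_j$ with $\SW(c_j)=0$. For each non-principal $\mathbf c$ with $Z_{\mathbf c}\neq\emptyset$, apply Lemma \ref{lem:null} to such an entry. Regard the resulting words as $j$-words, so that they define a family of rank three equations. Now choose $\qq$ so that Lemma \ref{lem:trans} holds for $T=0$ and for each of these finitely many families.

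In each case, the non-split full ideal solutions of level $l$ form a space of dimension $(d+\dim T-6l)+4l$. For $l\ge1$ this is at least two less than the dimension of the top level. So the full ideal solutions form a $(d+\dim T)$-cycle. In particular, $Z$ is a compact $d$-cycle.

\smallskip
\emph{The principal components.} These are finite sets in the top level, since $e(c)=e(c')=0$. At one of their points, the deformation operator is the sum of a diagonal part and an off-diagonal part. The diagonal part consists of the three Seiberg-Witten operators, and is invertible.

The off-diagonal part for a pair $i<j$ has weight $\pm(j-i)$. We give it the complex structure for which the weight is $j-i$. Up to lower order terms, it consists of the Dirac operators on $L_i$ and $L_j$, and of $d^*+d^+$ on $L_i\otimes L_j^{-1}$. Its complex index is therefore
$$
\nu_{ij}=1+1+\bigl(-2-\tfrac14(c_i-c_j)^2\bigr)=-\tfrac14(c_i-c_j)^2 .
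$$
Two of the $\nu_{ij}$ equal $k$ and the third is zero. Thus $d=4k$.

Near such a point, the Kuranishi model presents $Z$ as in Lemma \ref{lem:link}(d), with $\wt(H^2)/\wt(H^1)=2^{-\nu_{13}}$. To compare orientations, consider the connected space of split configurations of type $\mathbf c$. Over it, the determinant line is the product of the three Seiberg-Witten determinant lines and the determinant line of a complex operator. So the orientation of $Z$ differs from the complex orientation of the model by the product of the three Seiberg-Witten signs, times a sign depending only on $\mathbf c$. Hence
\begin{equation}\label{eq:principal}
\lambda_Z(\xi_{2k}|_{Z_{\mathbf c}})=\pm2^{-\nu_{13}}\SW(c)^2\SW(c').
\end{equation}
Here $\nu_{13}=0$ for $(c,c',c)$, and $\nu_{13}=k$ for the other two orderings.

\smallskip
\emph{The other components.} Let $\mathbf c$ be non-principal, with $T$ and $P$ as chosen above, and write $Z_{\mathbf c}=M_{c_j}\times X$. The space $X$ is compact. Consider the full ideal solutions of the family parametrized by $T$. Its fixed set contains $P\times X$ as an open subset. Delete the rest of the fixed set, and call the resulting cycle $\ZZ$.

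The zero set of the projection $\ZZ\to T$ is a $d$-cycle. Its fixed set is $Z_{\mathbf c}$, and it agrees with $Z$ near $Z_{\mathbf c}$. By Lemma \ref{lem:link}(b) and (c),
$$
\lambda_Z(\xi_{2k}|_{Z_{\mathbf c}})=\pm\lambda_{\ZZ}(\Theta\cup\xi_{2k}).
$$
The class $\Theta\cup\xi_{2k}$ lies in
$$
H^*_{G,c}(P\times X)=H_c^*(P)\otimes H^*(X)\otimes H^*(BG),
$$
and it equals $\operatorname{PD}[M_{c_j}]\otimes1\otimes\xi_{2k}$. This is zero, because $M_{c_j}$ is null-homologous in $P$. So the non-principal components contribute nothing.

\smallskip
By Lemma \ref{lem:link}(a), the three numbers \eqref{eq:principal} add up to zero. Therefore
$$
2^k\pm1\pm1\equiv0\pmod p .
$$
The left side lies between $2$ and $2^k+2<p$, which is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:D}}

By Lemma \ref{lem:proper}, $\F_h$ is finite and non-empty. Two operations produce new faces from old ones. The subset of a face on which an affine function attains its maximum is again a face. By Theorem \ref{thm:known}(a), the set of elements of $\B(Y\#n\cpbar)$ lying over a face of $\B(Y)$ is also a face.

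In the notation of that theorem,
\begin{equation}\label{eq:suma}
\sum a_i\le\sum a_i(a_i+1)/2\le e(c).
\end{equation}
If the two ends are equal, then every $a_i$ is $0$ or $1$, and the class on the blow-up has $e=0$. Let $\Delta$ be the convex hull of $\F_h$.

\smallskip
\emph{Every vertex $c$ of $\Delta$ has $e(c)=0$.} Suppose that $e=e(c)\ge1$, and blow up $e+1$ times. Among the classes over $c$, first maximize $\sum a_i$, and then maximize $a_1+\dots+a_{e-1}$. This leaves a face with two elements, given by $a=(1,\dots,1,1,0)$ and $a=(1,\dots,1,0,1)$. Both have expected dimension zero, and their difference has square $-8$. This contradicts Theorem \ref{thm:E}.

\smallskip
\emph{The ends of every edge of $\Delta$ differ by $2E$, with $E^2=-1$.} Let $c$ be one end. Let $c'$ be the nearest other element of $\F_h$ on the edge, and put $n=e(c')$. The elements of $\F_h$ on the edge have the form $c_s=c+s(c'-c)$, with $s=0$ or $s\ge1$. Since $h^\perp$ is negative definite, $e(c_s)$ is strictly concave in $s$. As $e(c)=0$, we get $e(c_s)<ns$ for $s>1$.

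Blow up $n$ times. By \eqref{eq:suma}, the affine function $\sum a_i-ns$ is non-positive on the classes over the edge. It vanishes only at $c+\sum E_i$ and $c'+3\sum E_i$. These two classes form a face and have expected dimension zero, so Theorem \ref{thm:E} gives
$$
(c-c')^2-4n=-4 .
$$
Since $(c-c')^2<0$, we conclude that $n=0$ and $(c-c')^2=-4$. Moreover $e(c_s)<0$ for $s>1$, so $c'$ is the other end of the edge.

\smallskip
Two integral classes of square $-1$ in $h^\perp$ are either orthogonal or equal up to sign. Let $E$ be an edge direction. Along an edge parallel to $E$ the square $c^2$ is unchanged, so $c\cdot E$ passes between $1$ and $-1$. Along any other edge $c\cdot E$ is constant. The edge graph of $\Delta$ is connected, so $c\cdot E=\pm1$ at every vertex.

Every element of $\F_h$ is characteristic and lies in $\Delta$, so it too has $c\cdot E=\pm1$. The component of $c$ orthogonal to all the edge directions is constant on $\Delta$. Both assertions of the theorem follow. \qed

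\section{Applications}\label{sec:app}

\subsection{Immersed spheres.}\label{subsec:immersed}

Let $\Sigma\in H_2(M;\Z)$ be represented by an immersed sphere with $\delta_+$ positive and $\delta_-$ negative double points. Put
$$
N=\Sigma^2,\qquad m=N-4\delta_+,
$$
and assume that $m\ge5$.

Blow up the positive double points, the negative double points, and $m$ further points of the sphere. Call the exceptional spheres $E_i$, $E'_k$ and $F_j$, respectively. The proper transform is an embedded sphere of square zero, in the class
$$
S=\Sigma-\sigma,\qquad\text{where }\ \sigma=2\sum E_i+\sum F_j .
$$
It meets $E_i$ in two positive points, $E'_k$ in two points of opposite sign, and $F_j$ in one positive point.

Let $Y$ be the result of surgery on $S$. Since $F_1\cdot S=1$, we have $H_1(Y;\Z)=0$ and $H_2(Y;\Z)=S^\perp/\Z S$. Thus
$$
b_2^+(Y)=1,\qquad b_2(Y)=\delta_++\delta_-+m .
$$
Two intersections with $S$ of opposite sign can be removed by tubing along an arc in $S$. So $Y$ contains
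\begin{itemize}
\item spheres of square $-2$ in the classes $F_j-F_{j+1}$,
\item spheres of square $-3$ in the classes $v_i=E_i-F_1-F_2$,
\item tori of square $-1$ in the classes $E'_k$.
\end{itemize}

Choose a non-zero $h\in H_2(M;\Z)$ orthogonal to $\Sigma$. It defines a class of positive square in $Y$, and we take the forward cone to contain it. Its orthogonal complement is $\Lambda\oplus\bigoplus\Z E'_k$, where $\Lambda$ is rationally spanned by the spheres listed above. This step uses $b_2(M)=2$.

We identify $\Lambda\otimes\Q$ with the orthogonal complement of $\sigma$ in the span of the $E_i$ and $F_j$. On this span we write $\langle\ ,\ \rangle$ for the negative of the intersection form, so that $|\sigma|^2=N$.

\begin{lem}\label{lem:lattice}
If $\Lambda$ contains a class of square $-1$, then $(\delta_+,N)$ is one of $(1,9)$, $(2,16)$, $(3,18)$, $(5,25)$.
\end{lem}

\begin{proof}
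An element of $\Lambda$ is represented by $z-\theta\Sigma$, where $z$ is an integral combination of the $E_i$ and $F_j$, and $\theta=\langle z,\sigma\rangle/N$. Under our identification it becomes $z-\theta\sigma$. Suppose that
$$
|z-\theta\sigma|^2=|z|^2-\theta^2N=1 .
$$
Replacing $z$ by $\pm z+n\sigma$, we may assume that $0\le\theta\le\frac12$. We cannot have $\theta=0$, since no basis vector is orthogonal to $\sigma$. We cannot have $\theta=\frac12$, since then $|z-\theta\sigma|^2\ge m/4>1$.

So all coordinates of $\theta\sigma$ lie strictly between $0$ and $1$, and all coordinates of $z$ are $0$ or $1$. Say that $z$ is the sum of $\alpha$ of the $E_i$ and $\beta$ of the $F_j$. Then $\theta N=2\alpha+\beta$, and
$$
\alpha+\beta-1=\theta(2\alpha+\beta)<\alpha+\beta/2 .
$$
Hence $\beta\le1$ and $N=(2\alpha+\beta)^2/(\alpha+\beta-1)$.

If $\beta=1$, then $N=4\alpha+4+1/\alpha$, so $(\alpha,N)=(1,9)$. If $\beta=0$, then $N=4\alpha+4+4/(\alpha-1)$, so $(\alpha,N)$ is $(2,16)$, $(3,18)$ or $(5,25)$. In each case $\alpha\le\delta_+\le(N-5)/4$ forces $\delta_+=\alpha$.
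\end{proof}

\begin{prop}\label{prop:main}
Suppose that $\Lambda$ contains no class of square $-1$, and let $c\in\F_h$. Then $c$ vanishes on every $(-2)$-sphere whose class lies in $\Lambda$, the numbers $\kappa_i=c\cdot v_i$ are $\pm1$, and
\begin{equation}\label{eq:main}
m+\frac4N\Bigl(\sum\kappa_i\Bigr)^2+\frac{(c\cdot h)^2}{h^2}=10 .
\end{equation}
\end{prop}

\begin{proof}
The only classes of square $-1$ orthogonal to $h$ are the $\pm E'_k$. By Theorem \ref{thm:D}, all elements of $\F_h$ have the same square and the same component in $\Lambda\otimes\Q$.

Let $v\in\Lambda$ be a non-zero class represented by a sphere. If $|c\cdot v|\ge-v^2$, then one of $c\pm2v$ lies in $\B$ by Theorem \ref{thm:known}(b). It then lies in $\F_h$, because $v\cdot h=0$, and this is impossible. Since $c$ is characteristic, the first two assertions follow.

Similarly, suppose that $|c\cdot E'_k|\ge3$. Applying Theorem \ref{thm:known}(b) to the torus gives an element of $\F_h$ with larger square than $c$. So $c\cdot E'_k=\pm1$.

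Let $\kappa=\sum\kappa_iE_i$. The functionals $c\cdot(\ )$ and $\langle\kappa,\ \rangle$ agree on the classes $F_j-F_{j+1}$ and $v_i$, which span $\sigma^\perp$. So the component of $c$ in $\Lambda\otimes\Q$ has square
$$
-|\kappa|^2+\langle\kappa,\sigma\rangle^2/N=-\delta_++\frac4N\Bigl(\sum\kappa_i\Bigr)^2 .
$$
Adding the other components gives
$$
c^2=\frac{(c\cdot h)^2}{h^2}-\delta_--\delta_++\frac4N\Bigl(\sum\kappa_i\Bigr)^2 .
$$
By Theorem \ref{thm:D}, this equals $10-\delta_+-\delta_--m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We must show that $m\le10$, and we may assume that $m\ge5$. The four cases of Lemma \ref{lem:lattice} have $m\le8$. In all other cases, \eqref{eq:main} gives $m\le10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A}, an embedded sphere has $a^2+b^2\le10$. The classes of square $10$ are characteristic. A characteristic sphere has square congruent to the signature modulo $16$ \cite{KeM}, so they are excluded.

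Conversely, suppose that $a^2+b^2\le9$. If $|a|,|b|\le2$, take connected sums of lines and conics. Up to symmetry, only $(3,0)$ remains. A negative double point is removed, with no change of homology class, by connected sum with $\cpbar$. Reversing orientations, a positive double point is removed in the same way by connected sum with $\CP$. Apply this to a nodal cubic in $\CP$.
\end{proof}

\begin{example}
The minimal genus of the class $(3,2)$ is one. The minimal numbers of positive double points of immersed spheres in the classes $(3,2)$, $(3,3)$ and $(4,2)$ are $1$, $2$ and $3$. In each case a connected sum of algebraic curves realizes the bound.
\end{example}

\subsection{Knots that are not slice in $\CP\#\CP$.}

Every knot bounds an immersed disc in $B^4$. So by Theorem \ref{thm:A}, the slice discs in $M$ of a given knot lie in finitely many homology classes. For the knots of Theorem \ref{thm:C} we combine a sharper upper bound with a standard lower bound.

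\begin{proof}[Proof of Theorem \ref{thm:C}]
Coning off the disc gives a sphere in $M$ with one singular point. Its link is the right-handed torus knot $K=T_{2,2g+1}$, so we may take the singularity to be $y^2=x^{2g+1}$. Put $N=\Sigma^2$ and $m=N-4g$.

\smallskip
\emph{The upper bound.} Suppose that $m\ge5$. After $g$ blow-ups the proper transform is smooth and lies in the class $\Sigma-2\sum_{i=1}^gE_i$. The exceptional curves in the classes $E_i-E_{i+1}$ are $(-2)$-spheres disjoint from it. The last exceptional curve $E_g$ is tangent to it, and after a small perturbation meets it in two positive points.

We now repeat \S\ref{subsec:immersed} with $\delta_+=g$ and $\delta_-=0$. The lattice $\Lambda$ is the same as before. It is rationally spanned by the spheres $F_j-F_{j+1}$, $v_g$ and $E_i-E_{i+1}$. Since $g\ge7$, Lemma \ref{lem:lattice} shows that it has no class of square $-1$. The proof of Proposition \ref{prop:main} gives $\kappa_g=\pm1$ and $\kappa_i=\kappa_{i+1}$, and \eqref{eq:main} yields
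\begin{equation}\label{eq:cusp}
m+\frac{4g^2}{4g+m}\le10 .
\end{equation}
The left side increases with $m$, and at $m=5$ it exceeds $10$ when $g\ge7$. Therefore $m\le4$.

\smallskip
\emph{The lower bound.} Write $\Sigma=(a,b)$ with $a,b\ge0$. Add a line in $M\#\CP$ to obtain the class $\Sigma'=(a,b,1)$, of square $n=N+1>0$. A regular neighborhood of the singular sphere is the trace of $n$-surgery on $K$. Its complement, with the orientation reversed, is negative definite, has $b_2=2$, and has boundary $S^3_n(K)$.

Let $c\in\Z^3$ be characteristic, with $c\cdot\Sigma'=n-2j$ and $0\le j\le n/2$. The inequality of Ozsv\'ath and Szab\'o \cite[Theorem 9.6]{OSd} and the surgery formula \cite[Proposition 1.6]{NW} give
$$
-c^2+\frac{(n-2j)^2}{n}+2\le4\,d(S^3_n(K),j)=\frac{(n-2j)^2}{n}-1-8V_j(K).
$$
For our knot, $V_j(K)=\max\{0,\lceil(g-j)/2\rceil\}$. Hence $4(g-j)\le c^2-3$.

Take $c=(a-\epsilon_a,\,b-\epsilon_b,\,1)$, where $\epsilon_a,\epsilon_b\in\{0,1\}$ are chosen to make the entries odd. Then $2j=\epsilon_aa+\epsilon_bb$, and
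$$
c^2-3=N-4j+\epsilon_a+\epsilon_b-2\le N-4j .
$$
Thus $4g\le N$.

\smallskip
Finally, $N$ is a sum of two squares. Such numbers have density zero, so for a set of $g$ of density one there is none in $[4g,4g+4]$. For $g=23$, none of $92,\dots,96$ is a sum of two squares.
\end{proof}

\begin{rem}
The hypothesis $g\ge7$ cannot be weakened. There is a rational plane quintic whose only singularity is $y^2=x^{13}$. Its connected sum with a conic has $g=6$ and $\Sigma^2=29=4g+5$. For this sphere the left side of \eqref{eq:cusp} is $10-\frac1{29}$.
\end{rem}

\end{document}
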